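\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\scri}{{\mathscr I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Conformal scattering at finite energy for the cubic wave equation:\\ generic existence and dense failure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

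\begin{quote}
We study the scattering operator of the real defocusing cubic wave equation on Minkowski spacetime for radiation fields which only have finite energy. It is a norm preserving homeomorphism between dense $G_\delta$ subsets of $L^2(\scri^-)$ and $L^2(\scri^+)$, but it has no continuous extension to any open set. The reason is that the incoming radiation does not determine the outgoing one. For each field in a dense set of smooth incoming fields, we construct a one parameter family of smooth solutions which scatter in both time directions and have pairwise distinct outgoing fields. These incoming fields decay like the inverse of the advanced time. The rate is sharp: the Goursat problem has a unique solution when the same bound holds with a small constant.
\end{quote}

\section*{Introduction}

A scattering theory should assign to each incoming radiation field one solution, and hence one outgoing radiation field. For linear waves, the natural class of radiation fields is that of finite energy. This goes back to Friedlander \cite{Fr}, and it remains true on black hole exteriors by the work of Nicolas \cite{Ni} and Dafermos--Rodnianski--Shlapentokh-Rothman \cite{DRS}. The defocusing quintic equation on Minkowski spacetime also has a complete scattering theory at finite energy (Bahouri--G\'erard \cite{BG}, Baskin--S\'a Barreto \cite{BS}).

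For the conformally invariant equation
\begin{equation}\label{E}\tag{E}
\square\phi+\phi^3=0,
\end{equation}
the known theories ask for more. Strauss \cite{St68} proved scattering for localized data, and Ginibre--Velo \cite{GV87} treated data of finite conformal energy. Baez--Segal--Zhou \cite{BSZ} obtained the scattering operator by solving a Goursat problem at null infinity. Following the linear work of Mason--Nicolas \cite{MN}, Joudioux \cite{J1,J2} extended this construction to asymptotically simple curved spacetimes, where he obtained an invertible, locally Lipschitz operator. If $F$ denotes the limit of $r\partial_t\phi$ on $\scri^-$ and $s$ the advanced time, the conformal norm controls $\int\langle s\rangle^2F^2$, whereas the energy is $\int F^2$.

The weight required for a solution to scatter has since been lowered by Yang \cite{Ya} and Shen \cite{Sh1,Sh2}, and Dodson \cite{Do} treated radial data in $\dot H^{1/2}\times\dot H^{-1/2}$. Much less is known at finite energy. The energy space theory of Ginibre--Velo \cite{GV89} does not cover \eqref{E}. Shen \cite{Sh3} proved scattering outside light cones for powers between three and five, the cubic power being excluded. Compactness arguments give asymptotic states and solutions with prescribed asymptotics (see Brodsky \cite{Br}, Matsumura \cite{Ma}, Strauss \cite{St78} and, for the Schr\"odinger equation, Nakanishi \cite{Na}), but they give no uniqueness.

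This paper decides whether the conformal scattering operator of \eqref{E} extends to the energy space. It does not, even on Minkowski spacetime, although it extends to a generic subset. No symmetry or smallness is assumed, and all solutions are real. We prove the following.
\begin{enumerate}
\item For a dense set of $F\in L^2(\scri^-)$, smooth and bounded by $C\langle s\rangle^{-1}$, a continuum of smooth solutions have the incoming field $F$, scatter at both ends, and have pairwise distinct outgoing fields (theorem \ref{main}).
\item Every $F\in L^2(\scri^-)$ is the incoming field of a solution which scatters in the past. This solution is unique if $|F|\le c|s|^{-1}$ near $i^-$, where $c$ is a small absolute constant (proposition \ref{existence} and theorem \ref{uniqueness}). Hence the condition $\int\langle s\rangle^\alpha F^2<\infty$ guarantees uniqueness if and only if $\alpha\ge1$.
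\item A generic finite energy solution scatters. The scattering operator is a homeomorphism between dense $G_\delta$ subsets of $L^2(\scri^\pm)$, and it has no continuous extension to any open set (theorem \ref{operator}).
\end{enumerate}

The first statement is the main one. A high frequency free wave $W$ acts on slow waves through the potential $3W^2$, whose average is the density of a distribution of light rays. We arrange these rays so that they form a self-similar cavity near $i^-$ and excite one of its modes by parametric resonance. This produces an unstable, discretely self-similar solution of \eqref{E}, and all the solutions on its unstable manifold have the same incoming field.

Several ideas are borrowed. Deducing non-uniqueness from an unstable self-similar solution is the scheme of Jia--\v Sver\'ak \cite{JS}, carried out for forced fluid equations by Vishik \cite{Vi} and Albritton--Bru\'e--Colombo \cite{ABC}; no force is used here. Resonance behind a high barrier was used for linear waves by Colombini--Petkov--Rauch \cite{CPR}; see also Petkov--Tzvetkov \cite{PT}. There the potential is prescribed, whereas here the field has to generate it. The passage from high frequency waves to light rays is analogous to Burnett's limit in relativity \cite{Bu}. Our function space is a variant of the one used by Pecher \cite{Pe} for self-similar solutions.

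The material is arranged as follows:
\begin{itemize}
\item Section 1 lists the classical results that we use.
\item Section 2 defines the traces of a finite energy solution on $\scri^\pm$.
\item Section 3 solves the Goursat problem and proves the uniqueness criterion.
\item Section 4 builds the unstable self-similar solution near $i^-$.
\item Section 5 continues its unstable manifold up to $\scri^+$.
\item Section 6 draws the consequences for the scattering operator.
\item The appendix contains two spectral lemmas.
\end{itemize}

\tableofcontents

\section*{Conventions and notations}

Points of $M=\R^{1+3}$ are written $z=(t,x)$, with $r=|x|$ and $\square=\partial_t^2-\Delta$.
\begin{itemize}
\item We write $\vec\phi=(\phi,\partial_t\phi)$, $\langle s\rangle=(1+s^2)^{1/2}$ and $L^aL^b=L^a(\R_t,L^b(\R^3_x))$.
\item A \emph{past set} is a Borel subset of $M$ which contains the causal past of each of its points. An example is the cone $\cC_v=\{t+r<v\}$.
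\item $G$ is the retarded inverse of $\square$:
$$
GN(t,x)=\frac1{4\pi}\int_{\R^3}\frac{N(t-|y|,x-y)}{|y|}\ud y .
$$
Its kernel is nonnegative. On a past set $P$, $GN$ only depends on $N|_P$.
\item $\cH^s=\dot H^s\times\dot H^{s-1}(\R^3)$ and $\cH=\cH^1$, with $\|h\|_\cH^2=\frac12\int(|\nabla h_0|^2+h_1^2)$. The free evolution is $U(t)$.
\item The energy space is $\cE=(\dot H^1\cap L^4)\times L^2$. A solution is identified with its Cauchy data at $t=0$, and its energy is
$$
E(\phi)=\|\vec\phi(t)\|_\cH^2+\tfrac14\|\phi(t)\|_{L^4}^4 .
$$
\end{itemize}

\section{Geometric and analytic preliminaries}

\subsection{Free waves and null infinity}

We identify $\scri^\pm$ with $\R\times\Sp$ through the coordinates $(s,\omega)=(t\mp r,x/r)$.

\begin{theorem}[\cite{Fr}; \cite{DKM}, theorem 2.1]\label{friedlander}
There are unitary maps $\cR^\pm:\cH\to L^2(\scri^\pm)$ with the following property. Let $\psi$ be the free wave with data $h$. As $t\to\pm\infty$, the functions $r\partial_t\psi(t)$ and $\mp r\partial_r\psi(t)$ of $(s,\omega)$ converge to $\cR^\pm h$ in $L^2$, and the angular part of $\nabla\psi(t)$ tends to zero in $L^2(\R^3)$.
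\end{theorem}

If $h$ is smooth and supported in $\{r\le r_0\}$, Kirchhoff's formula shows that $\psi$ is supported in $\{||t|-r|\le r_0\}$, that $\psi$ and its derivatives are $O(\langle t\rangle^{-1})$, and that $\cR^\pm h\in C_0^\infty$.

We use the dispersive estimate of Strichartz \cite{Str},
\begin{equation}\label{dispersive}
\Big\|\frac{\sin t\sqrt{-\Delta}}{\sqrt{-\Delta}}g\Big\|_{L^4}\lesssim|t|^{-1/2}\|g\|_{L^{4/3}} .
\end{equation}
We also use the Strichartz estimates \cite{GV95}: if $2<a,b<\infty$, $\frac1a+\frac1b=\frac12$, and $\psi$ is a free wave with data $h$, then $u=\psi+GN$ satisfies
\begin{equation}\label{strichartz}
\|u\|_{L^aL^b}+\sup_t\|\vec u(t)\|_{\cH^{2/a}}\lesssim\|h\|_{\cH^{2/a}}+\|N\|_{L^{b'}L^{a'}} .
\end{equation}
Applying this to truncations of $N$ in time shows that $U(-t)\vec u(t)$ tends to $h$ at $-\infty$ and has a limit at $+\infty$, in $\cH^{2/a}$. The same convergence holds in $\cH$ when $h\in\cH$ and $N\in L^1L^2$.

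\subsection{Cauchy problem}

The following facts are classical (see \cite{GV85,Sh2} for the first two and \cite{St68,BSZ} for the third).

\begin{theorem}\label{cauchy}
\begin{enumerate}
\item For data in $\cE$, equation \eqref{E} has a unique solution with $\vec\phi\in L^\infty_{loc}(\R,\cE)$. It is continuous in time, conserves $E$, and propagates at speed at most one.
\item For almost every $v$ and every $t<v$,
\begin{equation}\label{flux}
\frac14\int_{r<v-t}\phi(v-r,x)^4\ud x\le\int_{r<v-t}\Big(\frac12|\nabla_{t,x}\phi|^2+\frac14\phi^4\Big)(t,x)\ud x .
\end{equation}
\item For data in $C_0^\infty$, the function $\hat\phi=\frac12\langle t-r\rangle\langle t+r\rangle\phi$ extends smoothly to the Einstein cylinder, and the conformal energy is conserved. The latter is the sum of the nonnegative conformal energy of the free equation and of $\frac14\int(t^2+r^2)\phi^4\ud x$.
\end{enumerate}
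\end{theorem}

By Rellich's theorem and uniqueness, the flow is weakly sequentially continuous on $\cE$.

\section{A priori estimates and trace operators}

We give the proofs on $\scri^-$. Time reversal gives the corresponding statements on $\scri^+$. Integrating \eqref{flux} in $v$, we obtain
\begin{equation}\label{slab}
\int_{\cC_{v_2}\setminus\cC_{v_1}}\phi^4\le4E(\phi)(v_2-v_1).
\end{equation}

\begin{proposition}\label{trace}
For every $\phi\in\cE$, $U(-t)\vec\phi(t)$ has weak limits $h^\pm$ in $\cH$ as $t\to\pm\infty$. The trace operators
$$
T^\pm:\cE\longrightarrow L^2(\scri^\pm),\qquad T^\pm\phi=\cR^\pm h^\pm,
$$
are weakly sequentially continuous, and $\|T^\pm\phi\|^2\le E(\phi)$.
\end{proposition}

\begin{proof}
Let $\psi$ be a free wave with data $h\in C_0^\infty$. The derivative of $\langle U(-t)\vec\phi(t),h\rangle_\cH$ is $-\frac12\int\phi^3\partial_t\psi\ud x$. For negative times, $\psi$ is supported between two cones $\cC_v$, and $\|\partial_t\psi(t)\|_{L^4}^4\lesssim t^{-2}$. H\"older's inequality and \eqref{slab} give, for $t'<t<-1$,
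\begin{equation}\label{weakrate}
\big|\langle U(-t)\vec\phi(t)-U(-t')\vec\phi(t'),h\rangle_\cH\big|\le C_hE(\phi)^{3/4}|t|^{-1/4}.
\end{equation}
Such $h$ are dense, so the weak limit exists. It depends weakly continuously on $\phi$, because the flow does and \eqref{weakrate} is uniform on bounded sets. The inequality follows from the weak lower semicontinuity of the norm.
\end{proof}

\begin{remark}\label{truetrace}
$T^\pm\phi$ is the weak $L^2$ limit of $\frac r2(\partial_t\mp\partial_r)\phi(t)$, so it is the radiation field of $\phi$ itself. Indeed, the maps $h\mapsto\frac r2(\partial_t\mp\partial_r)\psi(t)$ are contractions which converge strongly to the unitary map $\cR^\pm$. Their adjoints therefore converge strongly, and one can apply these maps to $U(-t)\vec\phi(t)$.
\end{remark}

\begin{definition}
We set $\cE^\pm=\{\phi\in\cE:\|T^\pm\phi\|^2=E(\phi)\}$. A solution of the Goursat problem with data $F\in L^2(\scri^\pm)$ is an element $\phi\in\cE^\pm$ such that $T^\pm\phi=F$.
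\end{definition}

By conservation of energy, $\phi\in\cE^\pm$ if and only if $U(-t)\vec\phi(t)$ converges strongly in $\cH$ and $\|\phi(t)\|_{L^4}\to0$. We then say that $\phi$ \emph{scatters}. Geometrically, none of its energy goes through $i^\pm$.

\begin{lemma}\label{proper}
The map $T^\pm:\cE^\pm\to L^2(\scri^\pm)$ is norm continuous. If $\phi_n\in\cE^\pm$ and $T^\pm\phi_n\to F$, a subsequence of $(\phi_n)$ converges in $\cE$ to a solution of the Goursat problem with data $F$.
\end{lemma}

\begin{proof}
If $\phi_n\to\phi$ in $\cE^\pm$, the traces converge weakly and their norms converge. This proves the first claim. For the second, let $\phi$ be a weak limit of a subsequence. Then $T^\pm\phi=F$ and
$$
\|F\|^2\le E(\phi)\le\lim E(\phi_n)=\|F\|^2 .
$$
Thus $\phi\in\cE^\pm$ and both terms of the energy converge. Strong convergence follows from uniform convexity.
\end{proof}

\section{Goursat problem on $\scri^-$}

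\subsection{Existence of solutions}

The argument is the compactness method of \cite{St78,Na}.

\begin{proposition}\label{existence}
The Goursat problem has a solution for every $F\in L^2(\scri^-)$. If $F=\cR^-h$ with $h\in C_0^\infty$, it has a solution which vanishes in some cone $\cC_v$ and satisfies $\|\phi(t)\|_{L^4}\lesssim\langle t\rangle^{-1/2}$.
\end{proposition}

\begin{proof}
Let $\psi$ be the free wave with data $h\in C_0^\infty$, and let $\phi_n$ solve \eqref{E} with $\vec\phi_n(-n)=\vec\psi(-n)$. Since $\|\psi(t)\|_{L^4}^4\lesssim t^{-2}$, we have $E(\phi_n)\to\|h\|_\cH^2$, and the conformal energies of the $\phi_n$ are bounded. Hence $\|\phi_n(t)\|_{L^4}\lesssim\langle t\rangle^{-1/2}$ uniformly in $n$. For a fixed $v$, $\phi_n$ vanishes in $\cC_v\cap\{t\ge-n\}$.

A weak limit $\phi$ of a subsequence satisfies the same bound and vanishes in $\cC_v$. Estimate \eqref{weakrate} with $t'=-n$ shows that $T^-\phi=\cR^-h$. As $E(\phi)\le\|h\|_\cH^2$, we get $\phi\in\cE^-$. The general case follows by density and lemma \ref{proper}.
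\end{proof}

\subsection{Uniqueness up to the critical decay}

Let $\phi$ and $\tilde\phi$ solve the same Goursat problem. Write Duhamel's formula for their difference from a time $t_0$. As $t_0\to-\infty$, the free part tends to zero in $\cH$, hence in $L^\infty L^6$. Therefore, almost everywhere,
\begin{equation}\label{difference}
|\phi-\tilde\phi|\le\tfrac32\,G\big((\phi^2+\tilde\phi^2)|\phi-\tilde\phi|\big).
\end{equation}

\begin{lemma}\label{inversion}
Let $Z_k=\cC_{-2^k}\setminus\cC_{-2^{k+1}}$. For $k\ge n$,
$$
\|G(\one_{Z_k}N)\|_{L^4(Z_n)}\lesssim2^{-(k-n)/4}\|N\|_{L^{4/3}(Z_k)} .
$$
\end{lemma}

\begin{proof}
For $k<n+3$, this is \eqref{strichartz} with $a=b=4$. Otherwise, we bring $i^-$ to the origin by the inversion $\hat z=(-t,x)/\tau^2$, where $\tau^2=t^2-r^2$. This conformal map sends $\cC_0$ onto $\{\hat t>\hat r\}$ and preserves the time orientation. It transforms the relation $u=GN$ into $\hat u=G\hat N$, with $\hat u=\tau^2u$ and $\hat N=\tau^6N$. Since $\mathrm d\hat z=\tau^{-8}\mathrm dz$, it preserves $\|u\|_{L^4}$ and $\|N\|_{L^{4/3}}$.

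We have $\hat t+\hat r=1/|t+r|$, so $2^{-k-2}\le\hat t\le2^{-k}$ on $Z_k$. The images of $Z_k$ and $Z_n$ are thus separated by a time at least $2^{-n-3}$. Estimate \eqref{dispersive} and H\"older's inequality in time give the factor $2^{-n/4}2^{n/2}2^{-k/4}$.
\end{proof}

\begin{theorem}\label{uniqueness}
There is an absolute constant $\epsilon_0>0$ such that the Goursat problem has exactly one solution whenever $F\in L^2(\scri^-)$ satisfies
$$
\limsup_{v\to-\infty}\ |v|\int_{s<v}F^2\ud s\ud\omega<\epsilon_0 .
$$
\end{theorem}

\begin{proof}
Let $\phi,\tilde\phi$ be two solutions and $d=\phi-\tilde\phi$. They scatter, so by theorem \ref{friedlander} the right-hand side of \eqref{flux} tends to $\int_{s<v}F^2$ as $t\to-\infty$. There is therefore $n_0$ such that $\int_{Z_k}\phi^4$ and $\int_{Z_k}\tilde\phi^4$ are at most $4\epsilon_0$ for $k\ge n_0$. The past of $Z_n$ is covered by the $Z_k$ with $k\ge n$. Inequality \eqref{difference} and lemma \ref{inversion} give
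$$
\sup_{n\ge n_0}\|d\|_{L^4(Z_n)}\le C\epsilon_0^{1/2}\sup_{n\ge n_0}\|d\|_{L^4(Z_n)}<\infty .
$$
For small $\epsilon_0$, it follows that $d=0$ on $\cC_{-2^{n_0}}$.

If $d=0$ on $\cC_v$, then \eqref{difference}, \eqref{strichartz} and \eqref{slab} give
$$
\|d\|_{L^4(\cC_{v+\delta})}\le C\|F\|\,\delta^{1/2}\|d\|_{L^4(\cC_{v+\delta})} .
$$
So $d=0$ on $\cC_{v+\delta}$ for some $\delta>0$ independent of $v$, and hence everywhere.
\end{proof}

\section{Parametric resonance near $i^-$}

\subsection{Function spaces}

Let $R>1$. Its value is fixed in proposition \ref{rays}, and constants may depend on it. Equation \eqref{E} is invariant under the dilation
$$
D\eta(z)=R^{-1}\eta(z/R).
$$
We set $q=\frac{22}5$, $B_0=\{|t|<1\}$ and $B_n=\{R^{n-1}\le|t|<R^n\}$ for $n\ge1$. Let $X$ be the Banach space with norm
$$
\|\eta\|_X=\sup_{n\ge0}R^{n/11}\|\eta\|_{L^q(B_n)} .
$$
The map $D$ multiplies $L^q$ norms by $R^{-1/11}$. Hence, for $0\le n\le k$,
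\begin{equation}\label{dilation}
\|D^k\eta\|_X\le\|\eta\|_X,\qquad\|\one_{\{|t|<R^n\}}D^k\eta\|_X\le R^{(n-k)/11}\|\eta\|_X .
\end{equation}

\begin{lemma}\label{trilinear}
For $k,n\ge0$,
\begin{equation}\label{block}
\|G(\one_{B_k}N)\|_{L^q(B_n)}\lesssim R^{(5n+7k-8\max(k,n))/22}\|N\|_{L^{q/3}(B_k)} .
\end{equation}
Consequently, there is a constant $C_0$ such that
$$
\big\|G|\eta_1\eta_2\eta_3|\big\|_X\le C_0\|\eta_1\|_X\|\eta_2\|_X\|\eta_3\|_X .
$$
The same estimate holds for the advanced inverse of $\square$.
\end{lemma}

\begin{proof}
The operator in \eqref{dispersive} has norm $|t|$ on $L^\infty$. By interpolation, its norm from $L^{q/3}$ to $L^q$ is $O(|t|^{-4/11})$. For $|k-n|\le1$, \eqref{block} follows from Young's inequality in time, because $|t|^{-4/11}\in L^{11/6}_{loc}$. Otherwise the time difference is comparable to $R^{\max(k,n)}$, and \eqref{block} follows from H\"older's inequality.

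After insertion of the weights $R^{n/11}$ and $R^{-3k/11}$, the factor in \eqref{block} is at most $R^{-|k-n|/22}$, which is summable in $k$.
\end{proof}

Consider the past set $\cK=\cC_0\cap\{t\le-1\}$ and its bounded piece $Q=\cK\cap B_1$. Then $\cK$ is the disjoint union of the sets $R^nQ$, $n\ge0$. Let $Y=L^q(Q,\mathbb C)$. Given $\zeta\in\mathbb C$, we extend a field $\eta\in Y$ and a source $N\in L^{q/3}(Q)$ to $\cK$ by
$$
\eta^{[\zeta]}(R^nz)=\zeta^nR^{-n}\eta(z),\qquad N_{[\zeta]}(R^nz)=\zeta^nR^{-3n}N(z),\qquad z\in Q .
$$
For $|\zeta|\le1$ we have $\|\eta^{[\zeta]}\|_X\lesssim\|\eta\|_Y$. Define $G_\zeta N=(GN_{[\zeta]})|_Q$. By scaling, $GN_{[\zeta]}=(G_\zeta N)^{[\zeta]}$ on $\cK$.

By \eqref{block}, $G_\zeta:L^{q/3}(Q)\to Y$ is a power series in $\zeta$ whose $n$-th coefficient has norm $O(R^{-7n/22})$. It is thus holomorphic in the disc $\mathcal O=\{|\zeta|<R^{7/22}\}$. By the energy estimate, each coefficient maps $L^2(Q)$ into $H^1(Q)\cap L^6(Q)$, which embeds compactly in $Y$. Hence
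\begin{equation}\label{compact}
G_\zeta:L^2(Q)\longrightarrow Y\quad\text{is compact.}
\end{equation}
For $V\in L^{q/2}(Q)$, set $K_V(\zeta)\eta=G_\zeta(V\eta)$. This operator is compact on $Y$, as one sees by approximating $V$ by bounded functions.

\begin{definition}
A point $\zeta\in\mathcal O$ is a resonance of $V$ if $I+K_V(\zeta)$ is not injective. It is unstable if $|\zeta|<1$.
\end{definition}

The point $0$ is never a resonance. To see this, cut $Q$ into time slabs on which $V$ is small in $L^{q/2}$ and use causality.

\begin{lemma}\label{persistence}
Let $V_j=V_j'+V_j''$, where $V_j'\rightharpoonup V$ in $L^6(Q)$ and $V_j''\to0$ in $L^{q/2}(Q)$.
\begin{enumerate}
\item If $1$ is not a resonance of $V$, then $(I+K_{V_j}(1))^{-1}$ exists and is uniformly bounded for large $j$.
\item If $V$ has an unstable resonance, so does $V_j$ for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
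If $(\eta_j)$ is bounded in $Y\subset L^3(Q)$, then $(V_j'\eta_j)$ is bounded in $L^2(Q)$. It converges weakly to $V\eta$ when $\eta_j\to\eta$. By \eqref{compact}, $K_{V_j}$ converges compactly to $K_V$ in the sense of the appendix, and lemma \ref{abstract} applies.
\end{proof}

\subsection{A resonant distribution of light rays}

A light ray $x=y+t\theta$ is labelled by $(y,\theta)\in\R^3\times\Sp$.

\begin{proposition}\label{rays}
There exist $R>1$ and a function $f\ge0$ on $(\R^3\setminus\{0\})\times\Sp$ such that:
\begin{enumerate}
\item $\sqrt f$ is smooth, $f=0$ where $y\cdot\theta\le0$, and $R^2f(Ry,\theta)=f(y,\theta)$;
\item the density
$$
V(t,x)=\int_{\Sp}f(x-t\theta,\theta)\ud\theta
$$
belongs to $L^6(Q)$ and has an unstable resonance, and $1$ is not a resonance of $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use three parameters, chosen in this order: $\ell$ large, $\epsilon>0$ small and $\Lambda$ large. Set
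\begin{equation}\label{parameters}
\rho_0=\pi\ell,\quad\nu=\frac3\ell,\quad\kappa=\frac5{4\ell^2},\quad R=e^{2\pi/\nu},\quad\mathbb T=\R/(\log R)\Z,
\end{equation}
and $c_0=1/\cosh\rho_0$. Let $\beta,\beta_0\ge0$ be smooth functions. We require that $\beta(c)=0$ for $c\le c_0/3$, that $\beta(c)=1$ for $c\ge c_0/2$, and that $\beta_0(c)>0$ exactly when $c<c_0$. With $s=y\cdot\theta$ and $c=s/|y|$, define
$$
f(y,\theta)=\frac{\beta(c)^2}{4\pi s^2}\Big(\kappa+\epsilon\cos(\nu\log s)+\Lambda\beta_0(c)\Big).
$$
The first property holds if $\epsilon<\kappa$.

\emph{Step 1: the density in the conformal frame.} On $\cC_0$, write
$$
t=-\tau\cosh\rho,\qquad r=\tau\sinh\rho,\qquad\tau=e^{-\sigma}.
$$
Fix such a point and let $y=x-t\theta$. For the measure $\mathrm d\theta/4\pi$, the variable $s=|t|+x\cdot\theta$ is uniformly distributed on $[\tau e^{-\rho},\tau e^\rho]$, and $|y|^2=2|t|s-\tau^2$. It follows that $c$ ranges over $[1/\cosh\rho,1]$. The rescaled density $\hat V=\tau^2V$ has the form
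$$
\hat V=\hat V_1(\sigma,\rho)+\Lambda\hat V_0(\rho),\qquad(\sigma,\rho)\in\mathbb T\times\R_+,
$$
where $\hat V_0$ and $\hat V_1$ do not depend on $\Lambda$. The range of $c$ shows that $\hat V_0=0$ for $\rho\le\rho_0$ and $\hat V_0>0$ for $\rho>\rho_0$. In the cavity $\rho\le\rho_0$ we have $\beta=1$, and integration in $s$ gives
\begin{equation}\label{inside}
\hat V_1=\kappa+\epsilon\re\big(e^{i\nu\sigma}p(\rho)\big),\qquad p(\rho)=\frac{\sinh((1+i\nu)\rho)}{(1+i\nu)\sinh\rho} .
\end{equation}
Finally, $f\lesssim|y|^{-2}$ gives $V\lesssim\rho/(r|t|)$. Thus $V\in L^6(Q)$ and $0\le\hat V_0,\hat V_1\lesssim e^{-\rho}$.

\emph{Step 2: a growing mode.} Let $H_\Lambda=-\partial_\rho^2+\Lambda\hat V_0$ on $\R_+$, with the Dirichlet condition at $0$. For $\re\gamma>0$, the operator
$$
A_\Lambda(\gamma)=\big((\partial_\sigma+\gamma)^2+H_\Lambda\big)^{-1}
$$
is defined on $L^2(\mathbb T\times\R_+)$ by Fourier series in $\sigma$. Let $g=A_\Lambda(\gamma)u$. Pairing each Fourier mode of the equation with that of $(\partial_\sigma+\gamma)g$ and taking real parts gives
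\begin{equation}\label{resolvent}
\|(\partial_\sigma+\gamma)g\|^2+\|\partial_\rho g\|^2+\Lambda\int\hat V_0|g|^2\le(\re\gamma)^{-2}\|u\|^2 .
\end{equation}
So $A_\Lambda(\gamma)$ maps $L^2$ to $H^1$, uniformly in $\Lambda$ and locally uniformly in $\gamma$, and it is holomorphic in $\gamma$. Multiplication by $\hat V_1$ is compact from $H^1$ to $L^2$.

Let $A_\infty(\gamma)$ be the inverse of $(\partial_\sigma+\gamma)^2-\partial_\rho^2$ on $\mathbb T\times(0,\rho_0)$ with Dirichlet conditions, extended by zero. Suppose that $\Lambda_j\to\infty$, $\gamma_j\to\gamma$ and $u_j\to u$. By \eqref{resolvent}, any weak $H^1$ limit of $A_{\Lambda_j}(\gamma_j)u_j$ vanishes for $\rho>\rho_0$. It solves the equation in the cavity, so it equals $A_\infty(\gamma)u$. Hence $\hat V_1A_{\Lambda_j}$ converges compactly to $\hat V_1A_\infty$.

The operator $I+\hat V_1A_\infty(\gamma)$ is injective for large real $\gamma$. We fix $\ell$ and $\epsilon$ as in lemma \ref{cavity}, which provides a mode $g_\infty$ of the cavity with $0<\re\gamma<1$. For this $\gamma$, the function $\hat V_1g_\infty$ is a nonzero element of the kernel. We apply lemma \ref{abstract}, and then apply $A_\Lambda$ to the resulting kernel element. For large $\Lambda$, this gives $\gamma$ with $0<\re\gamma<1$ and a nonzero $g\in H^1_0(\mathbb T\times\R_+)$ such that
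$$
\big((\partial_\sigma+\gamma)^2-\partial_\rho^2+\hat V\big)g=0 .
$$

\emph{Step 3: return to $M$.} We have $g=-A_0(\gamma)(\hat Vg)$, and $A_0(\gamma)$ is the Laplace transform of the wave propagator on the half-line. By d'Alembert's formula, $w=e^{\gamma\sigma}g$ satisfies
\begin{equation}\label{dalembert}
w(\sigma,\rho)=-\frac12\int_{\{\sigma'-\rho'<\sigma-\rho<\sigma'+\rho'<\sigma+\rho\}}\hat Vw\ud\sigma'\ud\rho' .
\end{equation}
For fixed $\rho'$, the variable $\sigma'$ runs over an interval of length $2\min(\rho,\rho')$, on which $\sigma'<\sigma-\rho+\rho'$. Since $\hat V\lesssim e^{-\rho'}$, $\re\gamma<1$ and $g\in L^2$, we get $|w|\lesssim e^{(\sigma-\rho)\re\gamma}$. In particular $g$ is bounded, and a second use of \eqref{dalembert} gives
$$
|w|\lesssim\min(1,\rho)\,e^{(\sigma-\rho)\re\gamma}.
$$
As $r/|t|=\tanh\rho$ and $t\mp r=-e^{-(\sigma\mp\rho)}$, the function $\eta=w/r$ satisfies $|\eta|\lesssim|t|^{-1-\re\gamma}$ on $\cC_0$.

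We have $\hat V\,\mathrm d\sigma\,\mathrm d\rho=V\,\mathrm dt\,\mathrm dr$, so \eqref{dalembert} is the radial form of the equation $\eta=-G(V\eta)$. Moreover $R\eta(Rz)=R^{-\gamma}\eta(z)$. Hence $R^{-\gamma}$ is an unstable resonance of $V$.

\emph{Step 4: removing the resonance at $1$.} The operator $I+\mu K_V(1)$ is invertible for $\mu$ outside a discrete set. By lemma \ref{persistence}, $\mu V$ has an unstable resonance for $\mu$ close to $1$. We replace $f$ by $\mu f$, for a suitable real $\mu$.
\end{proof}

\subsection{Realization of the density by free waves}

From now on $R$, $f$ and $V$ are fixed. Given a function $w$ on $M$, we set
$$
w_k=D^kw,\qquad W=\sum_{k\in\Z}w_k,\qquad W_+=\sum_{k\ge0}w_k,\qquad\overline W=\sideset{}{'}\sum_k|w_k| .
$$
A primed sum runs over indices in $\Z$ at points where $|t|\ge1$, and over nonnegative indices where $|t|<1$. Thus $R\overline W(Rz)=\overline W(z)$ for $|t|\ge1$. For any function with this property, the $X$ norm is equivalent to the norm of $L^q(B_0\cup B_1)$.

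\begin{proposition}\label{waves}
There is a sequence of real free waves $w=w^{(j)}$, with smooth data supported in $\{r\le R\}$, such that, as $j\to\infty$:
\begin{enumerate}
\item[(a)] $\langle x\rangle^{1/2}\overline W$ is bounded in $L^{12}(B_0\cup B_1)$;
\item[(b)] $3W^2\rightharpoonup V$ in $L^6(Q)$;
\item[(c)] $\|\one_{\{t\ge\max(1,r)\}}\overline W\|_X\to0$;
\item[(d)] $\|G(W_+^3)\|_X+\|G(W^3)\|_{L^q(Q)}\to0$.
\end{enumerate}
\end{proposition}

Define $q_1$ by $\frac1{q_1}=\frac1q-\frac1{12}$, so that $q_1=\frac{132}{19}>6$. By (a) and H\"older's inequality, for $A\subset B_0\cup B_1$,
\begin{equation}\label{equi}
\|\overline W\|_{L^q(A)}\lesssim\|\langle x\rangle^{-1/2}\|_{L^{q_1}(A)}<\infty,
\end{equation}
uniformly in $j$. In particular $\overline W$ is bounded in $X$.

\begin{proof}
The waves are realizations of a Gaussian field of frequency $\lambda\to\infty$.

\emph{Step 1: the field.} Choose real functions $\chi\in C_0^\infty(R^{-1},R)$ and $\chi_1\in C_0^\infty(1,2)$ such that $\sum_{k\in\Z}\chi(R^{-k}r)^2=1$ for $r>0$ and $\int\chi_1(r)^2r^2\ud r=\frac13$. Set
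$$
a(y,\xi)=\chi(|y|)\,\chi_1(|\xi|)\sqrt{f(y,\xi/|\xi|)} .
$$
For $\lambda\ge1$, let $\psi_\xi$ be the complex free wave with data $(1,-i\lambda|\xi|)\,a(y,\xi)e^{i\lambda y\cdot\xi}$. Let $(e_n)$ be an orthonormal basis of $L^2(\R^3_\xi,\mathbb C)$, viewed as a real Hilbert space, and let $(\mathsf g_n)$ be independent standard Gaussian variables on a probability space $\Omega$. Define
$$
w(z)=\sum_n\mathsf g_n\re\int\psi_\xi(z)\overline{e_n(\xi)}\ud\xi .
$$
By Parseval's identity, the series of the data converges in $L^2(\Omega,H^m)$ for every $m$. So $w$ is almost surely a free wave with smooth data supported in $\{r\le R\}$. It is a centred Gaussian field with covariance
$$
\Gamma(z,z')=\re\int\psi_\xi(z)\overline{\psi_\xi(z')}\ud\xi .
$$

\emph{Step 2: a uniform bound.} We claim that, uniformly in $\lambda$,
\begin{equation}\label{variance}
\Gamma(z,z)^{1/2}\lesssim m(z):=\langle t\rangle^{-1}\one_{\{||t|-r|\le R\}} .
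\end{equation}
Let $\Sigma=\{y:|y-x|=|t|,\ |y|\le R\}$. This set is empty if $||t|-r|>R$, and its area is $O(\min(1,t^2))$. Kirchhoff's formula reads
$$
\psi_\xi(z)=\frac{\lambda+|t|^{-1}}{|t|}\int_\Sigma e^{i\lambda y\cdot\xi}\,b(y,\xi)\ud S(y).
$$
Here $b$ is supported in $1\le|\xi|\le2$ and is bounded with its $\xi$ derivatives, uniformly in $z$ and $\lambda$. Integration by parts in $\xi$ gives
$$
\Gamma(z,z)\lesssim\frac{(\lambda+|t|^{-1})^2}{t^2}\int_\Sigma\int_\Sigma\frac{\mathrm dS(y')\,\mathrm dS(y)}{(1+\lambda|y-y'|)^3} .
$$
A sphere meets a ball of radius $\delta$ in a set of area $O(\delta^2)$. The inner integral is therefore $O(\min(\lambda^{-2},t^2))$, and \eqref{variance} follows.

Let $m_k=D^km$ and $\overline m=\sum'm_k$. Since $w$ is Gaussian,
\begin{equation}\label{moments}
\|w_k(z)\|_{L^n(\Omega)}\le C_n\,m_k(z)\quad\text{for every }n<\infty .
\end{equation}
For $k\ge0$, the norm of $\langle x\rangle^{1/2}m_k$ in $L^{12}(B_0\cup B_1)$ is $O(R^{-k/4})$. For $k<0$, its norm in $L^{12}(B_1)$ is $O(R^{k/12})$. Hence $\langle x\rangle^{1/2}\overline m\in L^{12}(B_0\cup B_1)$ and $\overline m\in X$. By \eqref{moments}, the norm in (a) has bounded expectation.

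\emph{Step 3: the limit of the covariance.} Let $\tilde a(\xi',\xi)$ be the Fourier transform of $a$ in $y$, and let $\varpi=|\lambda\xi+\xi'|$. Then
$$
\psi_\xi(z)=\frac1{(2\pi)^3}\int e^{ix\cdot(\lambda\xi+\xi')}\Big(\cos t\varpi-i\lambda|\xi|\frac{\sin t\varpi}{\varpi}\Big)\tilde a(\xi',\xi)\ud\xi' .
$$
The bracket is bounded by $2+|t||\xi'|$. With $\theta=\xi/|\xi|$, we have $\varpi-\lambda|\xi|\to\theta\cdot\xi'$. For fixed $z$, dominated convergence gives
$$
e^{-i\lambda|\xi|(x\cdot\theta-t)}\psi_\xi(z)\longrightarrow a(x-t\theta,\xi)\quad\text{in }L^2(\R^3_\xi).
$$
If $z\ne z'$, then $(x-x')\cdot\theta\ne t-t'$ for almost every $\theta$. The Riemann--Lebesgue lemma in the variable $|\xi|$ yields
\begin{equation}\label{covariance}
\Gamma(z,z')\to0\ \text{ for }z\ne z',\qquad\Gamma(z,z)\to\frac13\int_{\Sp}\chi(|x-t\theta|)^2f(x-t\theta,\theta)\ud\theta .
\end{equation}

\emph{Step 4: the quadratic quantities.} All the limits below are dominated thanks to \eqref{moments}. We sum \eqref{covariance} over the scales and use the homogeneity of $f$. This gives $\Ex W(z)^2\to V(z)/3$ and $\Ex W(z)W(z')\to0$ for almost all $z,z'\in Q$. By Wick's formula, the covariance of $W(z)^2$ and $W(z')^2$ is $2(\Ex W(z)W(z'))^2$. Hence, for every $\varphi\in L^\infty(Q)$,
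$$
\int_Q(3W^2-V)\varphi\longrightarrow0\quad\text{in }L^2(\Omega).
$$
If $t>r$, then $(x-t\theta)\cdot\theta<0$, so $\Ex w_k(z)^2\to0$ for every $k$. The norm in (c) thus tends to zero in $L^q(\Omega)$.

\emph{Step 5: the cubic quantities.} Let
$$
\Theta=\sideset{}{'}\sum_{k,l,n}|G(w_kw_lw_n)| .
$$
This function dominates both functions in (d), and $R\Theta(Rz)=\Theta(z)$ for $|t|\ge1$. It suffices to show that $\Theta\to0$ in $L^q(\Omega\times(B_0\cup B_1))$.

By \eqref{moments}, the norm of $G(w_kw_lw_n)(z)$ in $L^6(\Omega)$ is $O(G(m_km_lm_n)(z))$. Let $m_+=\sum_{k\ge0}m_k$. The primed sum of these majorants is $G(m_+^3)$ on $B_0$. On $B_1$ it is the increasing limit of $D^{-k}G(m_+^3)$ as $k\to\infty$. Since $G(m_+^3)\in X$ by lemma \ref{trilinear}, this sum lies in $L^q(B_0\cup B_1)$.

By dominated convergence and interpolation, it remains to show that $G(w_kw_lw_n)(z)\to0$ in $L^2(\Omega)$, for fixed indices and almost every $z$. The second moment is an integral over two points $z',z''$ of the past light cone of $z$. Each point carries three Gaussian factors, so every Wick pairing contains a factor $\Gamma(R^{-i}z',R^{-i'}z'')$. This factor tends to zero for almost all $(z',z'')$ by \eqref{covariance}, and dominated convergence applies.

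\emph{Step 6: choice of the realizations.} Let $(\varphi_i)$ be a sequence of bounded functions which is dense in $L^{6/5}(Q)$. With probability at least $3/4$, the norm in (a) is bounded by a fixed constant. Given $j$, take $\lambda$ so large that, with probability at least $3/4$, the norms in (c) and (d) and the numbers $|\int_Q(3W^2-V)\varphi_i|$, $i\le j$, are all less than $1/j$. Let $w^{(j)}$ be a realization for which both events occur.
\end{proof}

\subsection{An unstable self-similar solution}

The index $j$ is omitted from the notation.

\begin{proposition}\label{family}
For large $j$, there are real functions $\eta_\vartheta\in X$, $\vartheta\in[0,1]$, such that
\begin{equation}\label{cone}
\eta_\vartheta+G\big((W+\eta_\vartheta)^3\big)=0\quad\text{on }\cK .
\end{equation}
Their restrictions to $\cC_{-1}$ are pairwise distinct, and $\sup_\vartheta\|\eta_\vartheta\|_X\to0$ as $j\to\infty$.
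\end{proposition}

\begin{proof}
A self-similar function $\eta^{[1]}$ solves \eqref{cone} if
$$
(I+K_{3W^2}(1))\eta=-G_1(W^3)-G_1(3W\eta^2+\eta^3)\quad\text{in }Y .
$$
By (b) and lemma \ref{persistence}, the operator on the left has a uniformly bounded inverse. By (a) and (d), the contraction principle gives a real solution $\eta$, which tends to zero as $j\to\infty$.

Set $\Phi=W+\eta$ and $K=K_{3\Phi^2}$. By lemma \ref{persistence} again, $3\Phi^2$ has an unstable resonance for large $j$. Fix such a $j$, and let $\zeta$ be a resonance of least modulus. Then $0<|\zeta|<1$, and $(I+K(\zeta'))^{-1}$ is bounded on the disc $|\zeta'|\le|\zeta|^2$.

Let $e\neq0$ be in the kernel of $I+K(\zeta)$. Every point of $Q$ has a dilate in $\cC_{-1}$, so $e^{[\zeta]}$ does not vanish identically there. Replacing $e$ by $ie$ if necessary, we may assume the same of $\re e^{[\zeta]}$.

Write $\zeta_{kl}=\zeta^k\bar\zeta^l$. We look for a family $d=(d_{kl})\in\ell^1(\mathbb N^2,Y)$ with $d_{lk}=\overline{d_{kl}}$, $d_{00}=0$, $d_{10}=e$ and
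$$
d_{kl}=-(I+K(\zeta_{kl}))^{-1}G_{\zeta_{kl}}\big(3\Phi\,(d*d)_{kl}+(d*d*d)_{kl}\big),\qquad k+l\ge2,
$$
where $*$ is convolution in the indices. The operators on the right are uniformly bounded, since $|\zeta_{kl}|\le|\zeta|^2$. We may scale $e$ to be as small as we like. The right-hand side is then a contraction of the ball of radius $\|e\|_Y$ in the unknowns $(d_{kl})_{k+l\ge2}$, and it preserves the reality condition.

For $0\le\vartheta\le1$, set
$$
\eta_\vartheta=\eta^{[1]}+\sum_{k,l}\vartheta^{k+l}d_{kl}^{[\zeta_{kl}]} .
$$
The series converges absolutely in $X$, and its sum is real. Expanding the cube with lemma \ref{trilinear} shows that $\eta_\vartheta$ solves \eqref{cone}. The derivative of this analytic curve at $\vartheta=0$ is $2\re e^{[\zeta]}$, which is not zero on $\cC_{-1}$. So the restrictions to $\cC_{-1}$ are distinct for small $\vartheta$. We restrict $\vartheta$ to an interval on which this holds and $\|\eta_\vartheta-\eta^{[1]}\|_X\le1/j$, and we rescale that interval to $[0,1]$.
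\end{proof}

\section{Non-uniqueness for the global Goursat problem}

\subsection{A causal decomposition}

Outside $\cC_{-1}$ the wave $W_+$ is still large. The next lemma shows that it can only amplify a perturbation a bounded number of times there.

\begin{lemma}\label{chain}
For every $\delta>0$, there are past sets $\cC_{-1}=P_0\subset P_1\subset\dots\subset P_J=M$ such that, for all large $j$,
$$
\|\one_{P_i\setminus P_{i-1}}\overline W\|_X\le\delta,\qquad1\le i\le J .
$$
\end{lemma}

\begin{proof}
For $|\alpha|\le1$, the set $\{t<\alpha r\}$ is a past set which is invariant under dilations. Fix a large $t_*>1$. After $P_0$, we take successively:
\begin{itemize}
\item $\cC_{-1}\cup\{t<\min(-t_*,\alpha r)\}$, where $\alpha$ runs through a fine subdivision of $[-1,0]$;
\item $\cC_{-1}\cup\{t<t'\}$, where $t'$ runs through a fine subdivision of $[-t_*,t_*]$;
\item $\{t<\max(t_*,\alpha r)\}$, where $\alpha$ runs through a fine subdivision of $[0,1]$;
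\item $M$.
\end{itemize}
The first difference $P_1\setminus P_0$ lies in $\{t<-1,\ (1-1/t_*)|t|\le r<|t|\}$. The last one is $\{t\ge\max(t_*,r)\}$, and it is handled by (c). Each of the others lies in a thin conical sector intersected with $\{|t|\ge1\}$, or in a thin time slab of $\{|t|\le t_*\}$.

For all but the last difference, the self-similarity of $\overline W$ bounds the $X$ norm by $L^q$ norms on thin sectors or thin slabs of $B_0\cup B_1$. By \eqref{equi}, these are small uniformly in $j$ once $t_*$ is large and the subdivisions are fine enough.
\end{proof}

\subsection{Solutions with the same incoming radiation}

\begin{theorem}[Non-uniqueness]\label{main}
There is a dense subset $\mathcal N$ of $L^2(\scri^-)$, consisting of smooth functions with $|F(s,\omega)|\le C_F\langle s\rangle^{-1}$, with the following property. For each $F\in\mathcal N$, there are smooth real solutions $\phi_\vartheta\in\cE^-\cap\cE^+$ of \eqref{E}, $\vartheta\in[0,1]$, such that
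$$
T^-\phi_\vartheta=F\quad\text{for all }\vartheta,\qquad T^+\phi_\vartheta\ne T^+\phi_{\vartheta'}\quad\text{for }\vartheta\ne\vartheta' .
$$
\end{theorem}

\begin{proof}
Let $\psi_*$ be a free wave with data $h\in C_0^\infty$. It suffices to find such fields $F$ arbitrarily close to $\cR^-h$.

Let $\phi_*$ be the solution given by proposition \ref{existence}. Interpolating its $L^4$ decay with its $L^6$ bound gives $\|\phi_*(t)\|_{L^q}\lesssim\langle t\rangle^{-4/11}$. Hence
\begin{equation}\label{tail}
\phi_*\in X,\qquad\|\one_{\{|t|\ge R^n\}}\phi_*\|_X\lesssim R^{-n/22} .
\end{equation}
Letting the initial time tend to $-\infty$ in Duhamel's formula, we get $\phi_*=\psi_*-G(\phi_*^3)$.

For large integers $j$ and $n$, set
$$
\psi=\psi_*+D^nW_+,\qquad\Psi=\phi_*+D^nW_+ .
$$
By \eqref{dilation}, $\Psi$ is bounded in $X$ uniformly in $j$ and $n$. We shall solve
\begin{equation}\label{integral}
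\phi=\psi-G(\phi^3).
\end{equation}

\emph{Step 1: the incoming field.} The dilation $D$ multiplies the $\cH^\alpha$ norm of a free wave by $R^{1/2-\alpha}$. So $\psi$ is a free wave with data in $\cH^\alpha$ for every $\alpha>\frac12$. If $F_w\in C_0^\infty$ is the incoming field of $w$, that of $\psi$ is
$$
F(s,\omega)=\cR^-h(s,\omega)+\sum_{k\ge n}R^{-k}F_w(R^{-k}s,\omega).
$$
This function is smooth and $O(\langle s\rangle^{-1})$. For fixed $j$, it tends to $\cR^-h$ in $L^2$ as $n\to\infty$.

\emph{Step 2: a uniform linear estimate.} Fix $\delta>0$ with $27C_0\delta^2\le\frac12$, and let $(P_i)$ be given by lemma \ref{chain}. By \eqref{tail}, $M$ is cut into finitely many slabs $\{t_{l-1}\le t<t_l\}$, the two extreme ones being unbounded, on which $\phi_*$ has $X$ norm at most $\delta$. The sets
$$
R^nP_{i-1}\cup\big(R^nP_i\cap\{t<t_l\}\big),
$$
ordered lexicographically in $(i,l)$, form an increasing chain of past sets from $\cC:=\cC_{-R^n}$ to $M$. Let $A_1,\dots,A_L$ be its successive differences. The number $L$ does not depend on $j$ or $n$, and \eqref{dilation} gives
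$$
\|\one_{A_i}\Psi\|_X\le2\delta .
$$

Let $X_0$ be the space of functions in $X$ which vanish on $\cC$. The operator $\mathcal Lu=u+3G(\Psi^2u)$ maps $X_0$ to itself. By causality, it is lower triangular for the decomposition $u=\sum_i\one_{A_i}u$. Its blocks are uniformly bounded, and its diagonal blocks differ from the identity by at most $12C_0\delta^2\le\frac12$. So $\mathcal L^{-1}$ exists and is bounded independently of $j$ and $n$.

\emph{Step 3: solution of the integral equation.} With $\phi=\Psi+\eta$, equation \eqref{integral} becomes
\begin{equation}\label{perturbation}
\eta+G(3\Psi^2\eta+3\Psi\eta^2+\eta^3)=-D^nG(W_+^3)-3G(\Psi\,\phi_*\,D^nW_+).
\end{equation}
By (d), the first term on the right tends to zero in $X$ as $j\to\infty$, uniformly in $n$. The second tends to zero as $n\to\infty$, uniformly in $j$. To see this, split its source at $|t|=R^{[n/2]}$ and use \eqref{dilation} and \eqref{tail}.

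For $k<0$, the wave $w_k$ is supported in $\{||t|-r|\le1\}$, so $W_+=W$ on $\cC_{-1}$. For large $n$, $\phi_*$ vanishes on $\cC$. By proposition \ref{family}, the function $\one_\cC D^n\eta_\vartheta$ therefore solves \eqref{perturbation} on $\cC$.

We look for $\eta=\one_\cC D^n\eta_\vartheta+u$ with $u\in X_0$. The equation on $\cC$ is unchanged. Outside $\cC$, it has the form
$$
\mathcal Lu=N_\vartheta-\one_{M\setminus\cC}\,G(3\Psi\eta^2+\eta^3),
$$
where $N_\vartheta\in X_0$ does not depend on $u$ and $\sup_\vartheta\|N_\vartheta\|_X\to0$ as $j,n\to\infty$. We now fix $j$ large. For all large $n$, the contraction principle gives a solution with $\|\eta\|_X\le\delta$. We obtain real solutions $\phi_\vartheta\in X$ of \eqref{integral} which are pairwise distinct on $\cC$ and satisfy
\begin{equation}\label{small}
\|\one_{A_i}\phi_\vartheta\|_X\le3\delta,\qquad1\le i\le L .
\end{equation}

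\emph{Step 4: scattering.} Write $\phi=\phi_\vartheta$. H\"older's inequality on each $B_k$ shows that $X\subset L^{11/3}L^{22/5}$, so $\phi^3\in L^{11/9}L^{22/15}$. Estimate \eqref{strichartz} with $(a,b)=(\frac{22}7,\frac{11}2)$ gives $\phi\in L^{22/7}L^{11/2}$. Interpolating these two bounds on $\phi$, with weights $\frac89$ and $\frac19$, we get $\phi\in L^{18/5}L^{9/2}$, that is, $\phi^3\in L^{6/5}L^{3/2}$. Now \eqref{strichartz} with $(a,b)=(3,6)$ gives $\phi\in L^3L^6$, that is, $\phi^3\in L^1L^2$.

It follows that $U(-t)\vec\phi(t)$ is bounded, tends to $\vec\psi(0)$ at $-\infty$, and has a limit at $+\infty$. This holds in $\cH^{7/11}$ and in $\cH^1$, hence in $\cH^{3/4}$. We have $\dot H^{3/4}\subset L^4$, and by density free waves with data in $\cH^{3/4}$ tend to zero in $L^4$. Therefore $\phi\in\cE^-\cap\cE^+$ and $T^-\phi=F$.

\emph{Step 5: smoothness.} Suppose that the spatial derivatives of $\phi$ of order at most $k$ lie in $L^3L^6$. This is true for $k=0$. Then $\nabla^k(\phi^3)\in L^1L^2$, and the derivatives of $\phi$ of orders $1$ to $k+1$ lie in $L^\infty L^2$.

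A derivative of $\phi^3$ of order $1$ to $k+1$ is a sum of products of one such derivative of $\phi$ and two factors in $L^3L^6$. It thus lies in $L^{3/2}L^{6/5}$. By \eqref{strichartz} with $(a,b)=(6,3)$, the derivatives of $\phi$ of orders $1$ to $k+1$ lie in $L^6L^3$. The same products are then in $L^{6/5}L^{3/2}$, which gives $\nabla^{k+1}\phi\in L^3L^6$. By induction, $\vec\phi$ is continuous with values in $\cH^k$ for every $k\ge1$. The equation then shows that $\phi$ is smooth.

\emph{Step 6: the outgoing fields.} Suppose that $T^+\phi_\vartheta=T^+\phi_{\vartheta'}$, and let $d=\phi_\vartheta-\phi_{\vartheta'}$. Both solutions are in $\cE^+$, so \eqref{difference} holds with the advanced inverse of $\square$. The future of $A_i$ is contained in $A_i\cup\dots\cup A_L$. If $d$ vanishes on $A_{i'}$ for all $i'>i$, lemma \ref{trilinear} and \eqref{small} give
$$
\|\one_{A_i}d\|_X\le27C_0\delta^2\|\one_{A_i}d\|_X\le\tfrac12\|\one_{A_i}d\|_X .
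$$
By descending induction, $d=0$ outside $\cC$, and in particular near $t=0$. Uniqueness for the Cauchy problem gives $d=0$ everywhere, so $\vartheta=\vartheta'$.
\end{proof}

\section{The scattering operator at finite energy}

Let $\mathcal U^\pm\subset L^2(\scri^\pm)$ be the set of data for which the Goursat problem has exactly one solution. We define
$$
\cE_{sc}=\{\phi\in\cE^-\cap\cE^+:\ T^-\phi\in\mathcal U^-,\ T^+\phi\in\mathcal U^+\},\qquad\mathcal D^\pm=T^\pm(\cE_{sc}).
$$

\begin{lemma}\label{good}
The set $\cE_{sc}$ contains all solutions with data in $C_0^\infty$.
\end{lemma}

\begin{proof}
By theorem \ref{cauchy}, $|\phi|\lesssim\langle t-r\rangle^{-1}\langle t+r\rangle^{-1}$. So $\phi^3\in L^1L^2$ and $\|\phi(t)\|_{L^4}\to0$, and $\phi$ scatters at both ends. By remark \ref{truetrace},
$$
T^\pm\phi=\partial_s\big(\langle s\rangle^{-1}\hat\phi|_{\scri^\pm}\big).
$$
This is $O(\langle s\rangle^{-2})$, because $\hat\phi|_{\scri^\pm}$ is a smooth function of $(\arctan s,\omega)\in[-\frac\pi2,\frac\pi2]\times\Sp$. Theorem \ref{uniqueness} and its time reverse apply.
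\end{proof}

\begin{theorem}[Scattering operator]\label{operator}
\begin{enumerate}
\item The sets $\cE_{sc}$ and $\mathcal D^\pm$ are dense $G_\delta$ subsets of $\cE$ and $L^2(\scri^\pm)$, and the maps $T^\pm:\cE_{sc}\to\mathcal D^\pm$ are homeomorphisms. Hence
$$
S=T^+\circ(T^-)^{-1}:\mathcal D^-\longrightarrow\mathcal D^+
$$
is a homeomorphism which preserves the $L^2$ norm.
\item At every point of the dense set $\mathcal N$, the operator $S$ has a continuum of strong limit values. This remains true if $S$ is restricted to the incoming fields of solutions with data in $C_0^\infty$. In particular, $S$ has no continuous extension to any nonempty open subset of $L^2(\scri^-)$, even for the weak topology of $L^2(\scri^+)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By proposition \ref{trace}, the function $E(\phi)-\|T^\pm\phi\|^2$ is nonnegative and upper semicontinuous on $\cE$. Its zero set $\cE^\pm$ is therefore a $G_\delta$. By lemma \ref{proper}, the data whose set of solutions has diameter at least $1/k$ form a closed set. Together with proposition \ref{existence}, this shows that $\mathcal U^\pm$ is a $G_\delta$.

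Since $T^\pm$ is continuous on $\cE^\pm$, the sets $\cE^\pm\cap(T^\pm)^{-1}(\mathcal U^\pm)$ are $G_\delta$. So is their intersection $\cE_{sc}$, which is dense by lemma \ref{good}.

By lemma \ref{proper}, $T^\pm$ is a homeomorphism from $\cE^\pm\cap(T^\pm)^{-1}(\mathcal U^\pm)$ onto $\mathcal U^\pm$. Hence $\mathcal D^\pm$ is a $G_\delta$ in $\mathcal U^\pm$, and thus in $L^2(\scri^\pm)$. It is dense, because it is the image of a dense subset of $\cE^\pm$ under a continuous map onto $L^2(\scri^\pm)$. This proves the first statement.

Let $F\in\mathcal N$, and let $(\phi_\vartheta)$ be given by theorem \ref{main}. Approximate $\phi_\vartheta$ in $\cE$ by solutions $\phi_{\vartheta,k}$ with data in $C_0^\infty$. By lemmas \ref{good} and \ref{proper}, the fields $F_{\vartheta,k}=T^-\phi_{\vartheta,k}$ lie in $\mathcal D^-$, and
$$
F_{\vartheta,k}\longrightarrow F,\qquad S(F_{\vartheta,k})\longrightarrow T^+\phi_\vartheta
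$$
strongly as $k\to\infty$. The limits $T^+\phi_\vartheta$ are pairwise distinct.
\end{proof}

\section*{Concluding remarks}

Some condition beyond finite energy is thus necessary in the conformal scattering theories of \cite{BSZ,J1,J2}. In the energy norm, the scattering operator is not uniformly continuous on any ball, so it is nowhere locally Lipschitz. Two questions are not settled here.
\begin{itemize}
\item We have shown that generic finite energy solutions scatter. We do not know whether $\cE^\pm=\cE$, that is, whether no solution can lose energy through $i^\pm$.
\item The proofs are given on Minkowski spacetime only. The resonance takes place at arbitrarily large scales, so we expect it to persist on asymptotically flat backgrounds, including black hole exteriors.
\end{itemize}

\appendix

\section{Appendix}

\subsection{Compact convergence of holomorphic families}

Let $Y$ be a complex Banach space and $\mathcal O\subset\mathbb C$ a connected open set. Let $K_j$ and $K$ be holomorphic families of compact operators on $Y$, parametrized by $\mathcal O$. We say that $K_j$ \emph{converges compactly} to $K$ if the following holds along every subsequence. Whenever $\zeta_j\to\zeta\in\mathcal O$ and $(\eta_j)$ is bounded, the sequence $K_j(\zeta_j)\eta_j$ is relatively compact, and it converges to $K(\zeta)\eta$ if $\eta_j\to\eta$. The next lemma is a standard fact about collectively compact approximation (see \cite{An}); we include its proof.

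\begin{lemma}\label{abstract}
Assume that $K_j$ converges compactly to $K$.
\begin{enumerate}
\item If $I+K$ is injective at each point of a compact set, then $(I+K_j)^{-1}$ exists and is uniformly bounded on this set for large $j$.
\item Suppose that $I+K$ is injective at some point, but not at $\zeta_0$. Then any given neighborhood of $\zeta_0$ contains, for all large $j$, a point where $I+K_j$ is not injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the first claim fails. By the Fredholm alternative there are, along a subsequence, points $\zeta_j\to\zeta$ of the compact set and unit vectors $\eta_j$ with $\eta_j+K_j(\zeta_j)\eta_j\to0$. A further subsequence of $(\eta_j)$ converges to a unit vector in the kernel of $I+K(\zeta)$, which is a contradiction.

For the second claim, the analytic Fredholm theorem gives arbitrarily small circles around $\zeta_0$ on which $I+K$ is injective. Suppose that $I+K_j$ is injective inside such a circle for infinitely many $j$. By the first claim and the maximum principle, $(I+K_j(\zeta_0))^{-1}$ is bounded along these indices. But $(I+K_j(\zeta_0))\eta\to0$ for any $\eta$ in the kernel of $I+K(\zeta_0)$, which is again a contradiction.
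\end{proof}

\subsection{Resonance in the closed cavity}

\begin{lemma}\label{cavity}
Let the parameters be as in \eqref{parameters}, and let $\hat V_1$ be given by \eqref{inside}. If $\ell$ is large and then $\epsilon>0$ is small, there exist $\gamma$ with $0<\re\gamma<1$ and a nonzero $g\in H_0^1(\mathbb T\times(0,\rho_0))$ such that
$$
\big((\partial_\sigma+\gamma)^2-\partial_\rho^2+\hat V_1\big)g=0 .
$$
\end{lemma}

\begin{proof}
We first check that the coupling coefficient
$$
p_1=\frac2{\rho_0}\int_0^{\rho_0}p(\rho)\sin^2(\rho/\ell)\ud\rho
$$
is not zero. We have $(1+i\nu)p=\cos\nu\rho+i\coth\rho\,\sin\nu\rho$. With $\rho=\ell x$, the imaginary part of $\frac\pi2(1+i\nu)p_1$ is
$$
\int_0^\pi\coth(\ell x)\sin3x\,\sin^2x\ud x\ \longrightarrow\ \int_0^\pi\sin3x\,\sin^2x\ud x=-\frac4{15}
$$
as $\ell\to\infty$. We fix $\ell$ so that $p_1\ne0$.

Put $\gamma=i\nu/2+\epsilon\mu$. The equation becomes $(L_0+\epsilon L_1)g=0$, where
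$$
L_0=(\partial_\sigma+\tfrac{i\nu}2)^2-\partial_\rho^2+\kappa,\qquad L_1=2\mu(\partial_\sigma+\tfrac{i\nu}2)+\re(e^{i\nu\sigma}p)+\epsilon\mu^2 .
$$
The operator $L_0$ is diagonal in the basis $e^{in\nu\sigma}\sin(k\rho/\ell)$, $n\in\Z$, $k\ge1$, with eigenvalues
$$
\frac{5-(3|2n+1|-2k)(3|2n+1|+2k)}{4\ell^2} .
$$
They vanish exactly when $k=1$ and $n\in\{0,-1\}$. Since $3|2n+1|-2k$ is odd, the other eigenvalues are bounded below in modulus by a positive multiple of $|n|+k$. So, on the orthogonal complement of the two dimensional kernel, $L_0^{-1}$ is bounded from $L^2$ to $H_0^1$. The operator $L_1$ is bounded from $H^1_0$ to $L^2$.

For $\mu$ in a fixed disc and $\epsilon$ small, a Neumann series eliminates the component of $g$ orthogonal to the kernel. What remains is a linear equation on the kernel. Its matrix is holomorphic in $\mu$ and equals
$$
\begin{pmatrix}i\nu\mu&p_1/2\\ \overline{p_1}/2&-i\nu\mu\end{pmatrix}+O(\epsilon).
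$$
Its determinant is $\nu^2\mu^2-|p_1|^2/4+O(\epsilon)$. By Rouch\'e's theorem, it vanishes at a point $\mu=|p_1|/(2\nu)+O(\epsilon)$. For small $\epsilon>0$, this gives $0<\re\gamma<1$.
\end{proof}

\end{document}
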